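\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{On the finiteness property for typical tuples of real or complex $2\times2$ matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A tuple of matrices has the finiteness property if its joint spectral radius is attained by a single finite product. Maesumi has conjectured that Lebesgue almost every tuple has this property. We prove the conjecture for tuples of any number of real or complex $2\times2$ matrices, throughout the open region in which every determinant has modulus less than half the square of the joint spectral radius. No invariant cone, separation condition or restriction on the signs of the determinants is assumed. We first show that extremal sequences typically have linear complexity, and then exclude aperiodic ones by analytic continuation to a family of Schr\"odinger cocycles.
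\end{abstract}

\section{Introduction}

Let $A=(A_1,\dots,A_m)$ be a tuple of real or complex $d\times d$ matrices, and let $\rho$ denote the spectral radius. Following Rota and Strang \cite{RS}, the \emph{joint spectral radius} of $A$ is
\[
\varrho(A):=\lim_{n\to\infty}\max\big\{|A_{i_n}\cdots A_{i_1}|^{1/n}: 1\le i_j\le m\big\}.
\]
One says that $A$ has the \emph{finiteness property} if $\varrho(A)=\rho(A_{i_n}\cdots A_{i_1})^{1/n}$ for some finite product. The exact computation of $\varrho$ usually consists in finding and certifying such a product \cite{GP,Jungers}.

Lagarias and Wang \cite{LW} conjectured that every tuple has this property. Bousch and Mairesse \cite{BM} showed otherwise, and further counterexamples were given in \cite{BTV,HMST,Koz}. These examples lie in one-parameter families of pairs of real $2\times2$ matrices whose optimal sequences are Sturmian. Within such families they are rare: Morris and Sidorov \cite{MS} proved that they form a set of Hausdorff dimension zero. Maesumi \cite[Conjecture 8]{Mae} conjectured that in the space of all tuples the counterexamples form a set of Lebesgue measure zero; see also the discussion in \cite{BL}.

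The closest results known to us concern real $2\times2$ matrices in special position. Laskawiec \cite{Las} describes several regions of pairs in which the optimal sequences are either very simple or Sturmian. Bochi and Rams \cite{BR} prove that optimal measures have zero entropy under hypotheses of domination and non-overlapping. For Birkhoff averages, typical periodicity has been established by Contreras \cite{Con}, by Gao, Shen and Zhang \cite{GSZ}, and by Hao, Koval and Li \cite{HKL}. Those theorems draw their perturbations from an infinite-dimensional space of functions. In Maesumi's problem there are only finitely many parameters, and trace identities prevent them from distinguishing certain periodic orbits from one another \cite{BL}.

In this paper we prove the conjecture for any number of real or complex $2\times2$ matrices, subject to the single inequality
\[
2\max_i|\det A_i|<\varrho(A)^2 .
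\]
The tuple may contain elliptic matrices and may generate a dense subgroup. In the complex case there is no order on the projective line, and hence no Sturmian structure to start from. We replace the order by an inequality for planar polygons. Our result falls short of the full conjecture: we prove nothing when $\frac12\varrho(A)^2\le\max_i|\det A_i|<\varrho(A)^2$, or when $d\ge3$.

\section{Notation and statement of results}

Fix $m\ge2$ and $\F\in\{\R,\C\}$. For a word $v=v_1\cdots v_n$ over $\{1,\dots,m\}$ we write $A_v:=A_{v_n}\cdots A_{v_1}$. Let $T$ be the shift on $\{1,\dots,m\}^{\mathbb Z}$, and put $x[i,j):=x_i\cdots x_{j-1}$ and $A(x,n):=A_{x[0,n)}$. The \emph{past} of $x$ is $(x_j)_{j<0}$, its \emph{future} is $(x_j)_{j\ge0}$, and $[v]:=\{x:x[0,|v|)=v\}$. The words occurring in a subshift $X$ form the set $\cL(X)$. Those of length $n$ form $\cL_n(X)$, which has cardinality $p_X(n)$. Euclidean norms are denoted by $|\cdot|$.

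A norm $\|\cdot\|$ on $\C^2$ is \emph{extremal} for $A$ if $\|A_i\|\le\varrho(A)$ for every $i$. Given such a norm, we define the subshift of extremal sequences (compare \cite{Mor2})
\[
Z:=\big\{x:\|A_{x[i,j)}\|=\varrho(A)^{j-i}\text{ for all }i<j\big\}.
\]
For every $n$ some word of length $n$ satisfies $\|A_v\|=\varrho(A)^n$, and its subwords satisfy the corresponding equality. Hence $Z$ is nonempty by compactness. If $Z$ contains a periodic point then $A$ has the finiteness property, by Gelfand's formula.

When $\varrho(A)>0$ we define $\theta(A):=\max_i|\det A_i|/\varrho(A)^2$. Since $|\det A_i|\le\rho(A_i)^2$ we have $\theta(A)\le1$, and if equality holds then one of the $A_i$ attains the joint spectral radius. We prove the following.

\begin{theorem}\label{main}
For Lebesgue almost every $A\in M_2(\F)^m$ with $\theta(A)<1/2$, an extremal norm exists, and for every extremal norm each minimal subshift of $Z$ is a periodic orbit. In particular, almost every such $A$ has the finiteness property.
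\end{theorem}

Since $\varrho(A)\ge\rho(A_v)^{1/|v|}$, the hypothesis can be checked on one product:

\begin{corollary}
Almost every $A\in M_2(\F)^m$ such that $\rho(A_v)^{2/|v|}>2\max_i|\det A_i|$ for some word $v$ has the finiteness property.
\end{corollary}

The inequality $\theta<1/2$, as opposed to $\theta<1$, is essential only in \S4. In \S5 we show that $Z$ typically has zero entropy and no overlaps. In \S\S6--7 we show that an infinite minimal subshift of $Z$ has linear complexity and a finitely generated group of frequencies. In \S8 we derive a contradiction. This progression, from zero entropy through transversality to an identity of the kind introduced by Bousch \cite{Bou}, follows that of \cite{GSZ}. There the identity is destroyed by perturbing the potential; here it must be refuted within the given family.

\section{The dominated splitting}

Let $\mathcal O$ be the set of tuples in $M_2(\F)^m$ with $\theta<1/2$ whose members are invertible, are not scalar, and have no common eigenvector in $\C^2$. Since $\varrho$ is continuous, $\mathcal O$ is open. It has full measure in $\{\theta<1/2\}$.

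Every $A\in\mathcal O$ has an extremal norm \cite{Bar,Jungers}. If $\xi$ minimises such a norm on the Euclidean unit sphere, then some $A_i\xi$ makes a definite angle with $\xi$, and $\|A_i\xi\|\le\varrho(A)\|\xi\|$. Hence there is a locally uniform constant $C_0$ such that
\begin{equation}\label{equiv}
|A_v|\le C_0\varrho(A)^{|v|}\quad\text{for all }v,\qquad |A_v|\ge C_0^{-1}\varrho(A)^{|v|}\quad\text{for }v\in\cL(Z).
\end{equation}

A subshift $Y$ is \emph{dominated} at $A\in GL_2(\C)^m$ if $|\det A_v|/|A_v|^2$ decays exponentially in $|v|$, uniformly over $v\in\cL(Y)$. We use the following simple form of the avalanche principle of \cite{GS}.

\begin{lemma}\label{aval}
Let $N\ge1$ and $0<\delta\le1$. Suppose that $|A_{vw}|\ge\delta|A_v||A_w|$ and $|\det A_v|\le\frac1{10}\delta^2|A_v|^2$ whenever $|v|=|w|=N$ and $vw\in\cL(Y)$. Then $Y$ is dominated at $A$.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector along the major axis of the image of the unit ball under $A_v$. The hypotheses give $|A_we|\ge0.9\,\delta|A_w|$. If $|A_v\xi|\ge\frac12\delta|A_v||\xi|$, then the sine of the angle between $A_v\xi$ and $e$ is at most $\delta/5$. Hence $|A_wA_v\xi|\ge\frac12\delta|A_w||A_v\xi|$. By induction, a word made of $j$ blocks of length $N$ has norm at least $(\delta/2)^j$ times the product of the norms of the blocks. The ratio in the definition of domination is then at most $(2/5)^j$.
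\end{proof}

Fix $A^0\in\mathcal O$. Let $Y$ be the subshift of finite type whose words of lengths $N$ and $2N$ satisfy $|A^0_v|\ge(2C_0)^{-1}\varrho(A^0)^{|v|}$. If $N$ is large, then by \eqref{equiv} and Lemma~\ref{aval} the subshift $Y$ is dominated throughout a ball $U\subset M_2(\C)^m$ centred at $A^0$. Let $Q\subset\mathcal O$ be the set of $\F$-points of a much smaller concentric open ball. By \eqref{equiv} we may assume that $Z\subset Y$ for every $A\in Q$ and every extremal norm. It suffices to prove Theorem~\ref{main} on $Q$.

A \emph{unit} will mean a holomorphic function on $U$ whose modulus lies between two positive constants independent of the words and sequences involved. Domination is stable under perturbation of the tuple and of the subshift, and it gives a holomorphically varying invariant splitting \cite{BG,Rue}. Thus, after shrinking $U$, there are $\tau<1$, column vectors $u(x)$ and row vectors $s(x)$, for $x\in Y$, with the following properties.
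\begin{enumerate}
\item They are bounded holomorphic functions on $U$, and $s(x)u(x)$ is a unit.
\item The vector $u(x)$ depends only on the past of $x$, and $s(x)$ only on its future. Altering $x$ outside $[-k,k]$ changes each by $O(\tau^k)$.
\item We have $A(x,n)u(x)=d_n(x)u(T^nx)$ and $s(T^nx)A(x,n)=d_n'(x)s(x)$, where $|d_n(x)|\asymp|A(x,n)|$. The cocycle
\[
e_n(x):=\frac{\det A(x,n)}{d_n(x)d_n'(x)}
\]
is $O(\tau^n)$.
\end{enumerate}
We normalise $u(x)$ and $s(x)$ by linear functionals which depend on finitely many symbols of $x$, and which are real if $\F=\R$. The ratio $d_n'(x)/d_n(x)$ is a unit, as is $d_n(y)/d_n(x)$ when $x[0,n)=y[0,n)$.

Write $[x,y]^-:=\det(u(x),u(y))$ and $[x,y]^+:=\det(s(x),s(y))$. If $x[0,n)=y[0,n)$ then
\begin{equation}\label{transport}
\begin{aligned}
[T^nx,T^ny]^-&=\text{unit}\cdot e_n(x)\,[x,y]^-,\\
[x,y]^+&=\text{unit}\cdot e_n(x)\,[T^nx,T^ny]^+ .
\end{aligned}
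\end{equation}
We shall make repeated use of the identity
\[
(sMu)(s'Mu')-(sMu')(s'Mu)=\det M\,\det(u,u')\det(s,s').
\]
Let $w$ be a word of length $n\ge2N$, and choose a base point $x^0\in Y\cap[w]$. For $x,y\in Y\cap[w]$ put
\[
\kappa:=e_n(x^0),\qquad a(x):=\frac{[x^0,x]^-}{s(x^0)u(x)},\qquad b(y):=\frac{[T^nx^0,T^ny]^+}{s(T^ny)u(T^nx^0)}.
\]
The denominators are units, because two points of $Y\cap[w]$ may be spliced along $w$. The differences $a(x)-a(y)$ and $b(x)-b(y)$ are unit multiples of $[x,y]^-$ and $[T^nx,T^ny]^+$ respectively. The identity above gives
\begin{equation}\label{coord}
s(T^ny)A_wu(x)=f_1(x)f_2(y)\big(1+\kappa a(x)b(y)\big)
\end{equation}
for certain nonvanishing $f_1,f_2$. It also shows that the cross-ratio
\[
R(x,y):=\frac{(s(y)u(x))\,(s(x)u(y))}{(s(x)u(x))\,(s(y)u(y))}
\]
satisfies
\begin{equation}\label{cross}
1-R(x,y)=\text{unit}\cdot[x,y]^-[x,y]^+=\frac{\kappa\,(a(x)-a(y))(b(x)-b(y))}{(1+\kappa a(x)b(x))(1+\kappa a(y)b(y))}.
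\end{equation}

Now fix $A\in Q$ and an extremal norm, and put $S_i:=A_i/\varrho(A)$. Let $\psi(x)$ and $\varphi(x)$ be $u(x)$ and $s(x)$ rescaled to have length one in this norm and its dual.

\begin{lemma}\label{calib}
For each $x\in Z$ there are multiples $\psi_j,\varphi_j$ of $\psi(T^jx),\varphi(T^jx)$ by scalars of modulus one such that $S_{x_j}\psi_j=\psi_{j+1}$, $\varphi_{j+1}S_{x_j}=\varphi_j$ and $\varphi_j\psi_j=1$ for all $j\in\mathbb Z$.
\end{lemma}

\begin{proof}
Choose a vector $\xi_k$ and a covector $\eta_k$ of length one with $\eta_kS_{x[-k,k)}\xi_k=1$. For fixed $j$, both $S_{x[-k,j)}\xi_k$ and $\eta_kS_{x[j,k)}$ have length one. By domination their directions converge to those of $u(T^jx)$ and $s(T^jx)$ as $k\to\infty$. Pass to a subsequence.
\end{proof}

For $x,y\in Z\cap[w]$ we define $\sigma(x,y):=-\log|\varphi(T^ny)S_w\psi(x)|$. Then
\begin{equation}\label{slack}
\sigma(x,y)\ge0,\qquad\sigma(x,x)=0,\qquad|R(x,y)|=e^{-\sigma(x,y)-\sigma(y,x)}\le1 .
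\end{equation}
The last inequality is a version of the cross-ratio inequality of \cite{BR}.

Below, $D$ denotes the complex derivative with respect to the tuple, and $\nabla$ the gradient along $Q$.

\begin{lemma}\label{disc}
For almost every $A\in Q$ there are $\chi>0$ and a linear functional $\gamma$ such that, uniformly in $x\in Z$,
\[
\log|e_n(x)|=-\chi n+O(\sqrt n),\qquad D\log e_n(x)=n\gamma+O(\sqrt n).
\]
\end{lemma}

\begin{proof}
On $Q$ the function $\beta:=\log\varrho$ is the maximum of $\int\log|d_1|\,d\nu$ over invariant measures $\nu$ on $Y$. These functions have uniformly bounded Hessians, so $\beta$ is semiconvex. By Alexandrov's theorem, for almost every $A$ we have $\beta(A+E)\le\beta(A)+\nabla\beta(A)\cdot E+C|E|^2$.

Let $x\in Z$. By \eqref{equiv} we have $\log|d_n(x)|\le n\beta+O(1)$ on $Q$, with equality up to $O(1)$ at $A$. The Hessian of $\log|d_n(x)|$ is $O(n)$. Taking $|E|=n^{-1/2}$ we obtain $\nabla\log|d_n(x)|=n\nabla\beta+O(\sqrt n)$ at $A$.

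In the direction which rescales $A_i$, the left-hand side counts the occurrences of $i$ in $x[0,n)$. Hence $\log|\det A(x,n)|$ and $D\log\det A(x,n)$ are also linear in $n$ up to $O(\sqrt n)$. The result follows.
\end{proof}

From now on $A$ is \emph{typical}: it avoids the null set of Lemma~\ref{disc} and the countably many null sets which arise below. None of these sets depends on the choice of norm. Constants may depend on $A$ and on the norm.

\section{Two transversality estimates}

Our first estimate shows that the contraction rate along $Z$ really varies with the tuple. In the complex case this makes the argument of $e_n$ rotate at a speed proportional to $n$.

\begin{lemma}\label{speed}
The functional $\gamma$ is not zero.
\end{lemma}

\begin{proof}
Let $\nu$ be an invariant measure on $Z$. Choose $i$ with $\nu[i]>0$, and let $\nu_i$ be the normalised restriction of $\nu$ to $[i]$. Replace $A_i$ by $A_i(I+tB)$, where $\operatorname{tr}B=0$. Differentiating $A_{x_0}u(x)=d_1(x)u(Tx)$ and applying $s(Tx)$, we find that the derivative of $\log d_1$ equals $1_{[i]}\,\varphi B\psi/(\varphi\psi)$ up to a coboundary.

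Suppose that $\gamma=0$, and adjust phases so that $\varphi\psi=1$. Then $\int\psi\varphi\,d\nu_i$ has trace one and is orthogonal to every traceless matrix, so it equals $I/2$. By Lemma~\ref{calib} we may write $\varphi=\varphi^+S_i$, where $\varphi^+$ has length one. The Cauchy--Binet formula gives
\[
\frac14=\frac{\det S_i}{2}\iint\det\big(\psi(x),\psi(y)\big)\det\big(\varphi^+(x),\varphi^+(y)\big)\,d\nu_i(x)\,d\nu_i(y).
\]
Put $G:=\int\psi\psi^*\,d\nu_i$ and $H:=\int(\varphi^+)^*\varphi^+\,d\nu_i$. By the Cauchy--Schwarz inequality, the modulus of the double integral is at most
\[
2\sqrt{\det G\det H}\le\operatorname{tr}(GH)=\iint|\varphi^+(y)\psi(x)|^2\,d\nu_i(x)\,d\nu_i(y)\le1 .
\]
Hence $|\det S_i|\ge1/2$, a contradiction.
\end{proof}

The second estimate is an analogue of the transversality argument of Falconer and Solomyak for self-affine sets \cite{Fal,Sol}.

\begin{lemma}\label{trans}
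There is $c>0$ such that $|[x,y]^+|+|\nabla[x,y]^+|\ge c$ at $A$ for all $x,y\in Z$ with $x_0\ne y_0$. The same holds for $[x,y]^-$ when $x_{-1}\ne y_{-1}$.
\end{lemma}

\begin{proof}
Transposing and reversing time reduces the second statement to the first. By compactness it suffices to show that the gradient is nonzero when $[x,y]^+=0$.

Apply Lemma~\ref{calib} to $x$ and $y$, obtaining $\varphi_k$ and $\varphi_k'$ with $\varphi_0=\varphi_0'$. Let $J$ be the rotation through $\pi/2$, and put $\xi:=J\varphi_0^T$. Since $MJM^T=(\det M)J$, we have $S_{x[0,k)}\xi=(\det S_{x[0,k)})J\varphi_k^T$.

Replace each $S_i$ by $S_i(I+tB_i)$, and rescale $s(x)$ to equal $\varphi_0$ at $t=0$. The quantity $s(x)\xi$ vanishes at $t=0$ and is a multiple of $s(T^nx)S_{x[0,n)}\xi$. Differentiating and letting $n\to\infty$ gives
\[
\frac{d}{dt}\,s(x)\xi\,\Big|_{t=0}=\sum_{k\ge0}(\det S_{x[0,k)})\,\varphi_kB_{x_k}J\varphi_k^T ,
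\]
and likewise for $y$. The derivative of $[x,y]^+$ is a nonzero multiple of the difference of these two series.

Take $B_{x_0}=-B_{y_0}=\psi_0\psi_0^TJ^{-1}$, and let the other $B_i$ vanish. These matrices may be taken real if $\F=\R$. For every covector $\varphi$ we have $\varphi B_{x_0}J\varphi^T=(\varphi\psi_0)^2$. The two series therefore begin with $1$ and $-1$, and their $k$th terms have modulus at most $\theta^k$. Their difference has modulus at least $2-2\theta/(1-\theta)>0$.
\end{proof}

\section{Zero entropy and separation}

In this section we show that, at a typical tuple, a function described by few symbols cannot be very small unless its gradient is small too. We then give two applications.

\begin{lemma}\label{small}
Let $F$ be pluriharmonic on $U$ with $|F|\le1$, and let $n,t\ge1$.
\begin{enumerate}
\item The set $\{|\nabla F|>t|F|+e^{-n}\}\cap Q$ has measure at most $Cn^2/t$.
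\item If $\sup_Q|F|\ge e^{-n}$, then $\{|F|<e^{-t}\}\cap Q$ has measure at most $Ce^{-t/(Cn)}$.
\end{enumerate}
The same holds, with a different $C$, for the derivatives of $F$ of order at most two.
\end{lemma}

\begin{proof}
Restrict $F$ to a real line meeting $Q$. The restriction extends to a bounded holomorphic function on a disc much larger than the segment lying in $Q$. Suppose that this function or its derivative is at least $ce^{-n}$ somewhere on the segment. By Jensen's formula and the Borel--Carath\'eodory inequality it has the form $e^{G(z)}\prod_j(z-z_j)$, with $O(n)$ factors, and with $\re G$ and $G'$ both $O(n)$ on the segment.

For (1) we may assume that $t$ exceeds a large multiple of $n$. The logarithmic derivative can then exceed $ct$ only within distance $O(n/t)$ of some $z_j$. Integrate over lines parallel to the axes. For (2), apply Cartan's lemma to the product on each line through a point where $|F|$ is nearly maximal, and use polar coordinates.
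\end{proof}

Let $K(\omega)$ denote the prefix-free Kolmogorov complexity of a finite list $\omega$ of words and integers \cite{LV}. We use only Kraft's inequality $\sum_\omega2^{-K(\omega)}\le1$ and upper bounds given by explicit encodings. Put $K_X(n):=\max\{K(v):v\in\cL(X),\ |v|\le n\}$. Listing $\cL_L(X)$ and cutting a word into blocks of length $L$ gives
\begin{equation}\label{dict}
K_X(n)\le C\big(L\,p_X(L)+(n/L)\log(2p_X(L))+\log n\big).
\end{equation}
Summing the bound of Lemma~\ref{small}(1) over $\omega$ and $n$ yields the following.

\begin{corollary}\label{dioph}
Let $(F_\omega)$ be a fixed family of pluriharmonic functions on $U$, bounded by $1$. For almost every $A\in Q$ there is $C$ such that for all $\omega$ and $n$,
\[
|\nabla F_\omega(A)|\le Cn^42^{K(\omega)}|F_\omega(A)|+e^{-n}.
\]
\end{corollary}

\begin{proposition}\label{entropy}
For typical $A$ the subshift $Z$ has zero topological entropy.
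\end{proposition}

\begin{proof}
Fix a small $\varepsilon>0$ and a large $C_1$, both depending only on $U$. Consider quintuples $\omega=(l,l',w,r,r')$ of words of length $n$ with $lwr,\,l'wr'\in\cL(Y)$. For each, select $x_\omega,y_\omega\in Y$ which read $lwr$ and $l'wr'$ on $[-n,2n)$, and put $F_\omega:=\log|R(x_\omega,y_\omega)|$.

Call $\omega$ \emph{exceptional} at $A$ if $|\nabla G|>e^{\varepsilon n}|G|+e^{-C_1n}$ for some partial derivative $G$ of $F_\omega$ of order $0$, $1$ or $2$. By Lemma~\ref{small}(1), Markov's inequality and the Borel--Cantelli lemma, a typical $A$ has the following property. For every subshift of finite type $Y'\subset Y$ and all large $n$, at most $e^{-\varepsilon n/2}p_{Y'}(n)^5$ elements of $\cL_n(Y')^5$ are exceptional.

Suppose that $Z$ has entropy $h>0$. Choose $Y'\supset Z$ of entropy less than $h+\delta$, where $\delta$ is much smaller than both $\varepsilon$ and $\varepsilon h$. By two applications of the Cauchy--Schwarz inequality and one of H\"older's, the number of quintuples with
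\[
lwr,\ lwr',\ l'wr,\ l'wr'\in\cL(Z)
\]
is at least $p_Z(3n)^4/p_Z(n)^7\ge e^{(5h-7\delta)n}$. At most $2e^{(5-\varepsilon)(h+\delta)n}$ of them have $l,l'$ sharing a suffix, or $r,r'$ sharing a prefix, of length at least $\varepsilon n$. So for every large $n$ there is such a quintuple which has neither of these defects and is not exceptional.

Apply \eqref{slack} to two points of $Z$ reading $lwr$ and $l'wr'$, and then to two points reading $lwr'$ and $l'wr$. By \eqref{cross}, the two values of $\log|R|$ equal $F_\omega(A)$ and $-F_\omega(A)$ up to errors $O(|\kappa|\tau^n)$. Both values are non-positive, so $F_\omega(A)=O(|\kappa|\tau^n)$.

Let $[-i,n+j)$ be the maximal interval around $w$ on which $x_\omega$ and $y_\omega$ agree. By \eqref{transport} and \eqref{cross} we have $1-R=EP$, where $E$ is a unit multiple of $e_{n+i+j}(T^{-i}x_\omega)$ and
\[
P=[T^{-i}x_\omega,T^{-i}y_\omega]^-\,[T^{n+j}x_\omega,T^{n+j}y_\omega]^+ .
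\]
By Lemma~\ref{trans} each factor of $P$ has $1$-jet bounded away from zero at $A$. Hence the $2$-jet of $P$ is bounded away from zero.

On the other hand $|E|\ge|\kappa|e^{-C\varepsilon n}$, and $\omega$ is not exceptional. So if $\varepsilon$ is small, all derivatives of $R$ of orders $1$ to $3$ are $O(|E|e^{-\varepsilon n})$ at $A$. It follows that at $A$,
\[
\partial^\alpha P=P\,E\,\partial^\alpha(1/E)+o(1)\qquad(|\alpha|\le3).
\]
Here $E\,\partial^\alpha(1/E)=O(n^{|\alpha|})$. By Lemmas~\ref{disc} and \ref{speed}, some third derivative makes this quantity at least $cn^3$ in modulus. The derivatives of $P$ are bounded, so $P(A)=O(n^{-3})$. The $2$-jet of $P$ therefore tends to zero, a contradiction.
\end{proof}

By \eqref{dict} we now have $K_Z(n)=o(n)$.

\begin{proposition}\label{sep}
Let $A$ be typical, and suppose that the pasts of $x,y\in Z$ agree in exactly their last $j$ symbols. Then $|[x,y]^-|\asymp|e_j(T^{-j}x)|$, and
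\[
\log|[x,y]^-|=-\chi j+O(\sqrt{j+1}),\qquad D\log[x,y]^-=j\gamma+O(\sqrt{j+1}).
\]
The corresponding statements hold for futures and $[x,y]^+$.
\end{proposition}

\begin{proof}
By \eqref{transport}, Lemma~\ref{disc} and compactness, it suffices to show that $[x,y]^-\ne0$ when $x_{-1}\ne y_{-1}$. For each $v\in\cL(Y)$ select $x_v\in Y$ whose past ends in $v$. Apply Corollary~\ref{dioph} to the real and imaginary parts of the functions $[x_v,x_{v'}]^-$.

Suppose that $[x,y]^-=0$, and take $v=x[-n,0)$ and $v'=y[-n,0)$. Then $[x_v,x_{v'}]^-=O(\tau^n)$ at $A$, while its gradient is bounded below by Lemma~\ref{trans}. Hence $c\le Cn^42^{o(n)}\tau^n+e^{-n}$, which is false for large $n$. Futures are treated in the same way.
\end{proof}

For the rest of the paper we suppose, for a contradiction, that $A$ is typical and that $X\subset Z$ is an infinite minimal subshift. We write $p:=p_X$.

\section{Cycles in extension graphs}

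Throughout this section $\F=\C$. For $w\in\cL(X)$ let $G_k(w)$ be the following bipartite graph. Its left vertices are the words $l$ of length $k$ with $lw\in\cL(X)$, and its right vertices are the words $r$ of length $k$ with $wr\in\cL(X)$. We join $l$ to $r$ when $lwr\in\cL(X)$.

A cycle in $G_k(w)$ forces the real part of a certain holomorphic function to be very small. The next lemma shows that its imaginary part is not small.

Given $a_1,\dots,a_g,b_1,\dots,b_g\in\C$ and an oriented cycle $\Gamma$ in the complete bipartite graph on these $2g$ indices, put
\[
\langle h,h'\rangle_\Gamma:=\sum_{(i,j)\in\Gamma}\pm\,h(a_i)h'(b_j),\qquad H_\Gamma:=\langle\mathrm{id},\mathrm{id}\rangle_\Gamma ,
\]
where the sign records the direction in which the edge is traversed.

\begin{lemma}\label{planar}
Let $F_i,G_j\in\R$ and $\eta>0$. Suppose that the numbers $\sigma_{ij}:=F_i+G_j-\re(a_ib_j)$ are all at least $-\eta$, and are at most $\eta$ on the edges of a cycle $\Gamma_0$. Put $\eta':=2g(10g)^{3g^2}\eta$. Then $\Gamma_0$ is a sum of cycles $\Gamma$, each of which satisfies
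\[
|\re H_\Gamma|\le\eta',\qquad|\langle h,h'\rangle_\Gamma|\le|H_\Gamma|+\eta'
\]
for all $1$-Lipschitz functions $h,h'\colon\C\to\R$.
\end{lemma}

\begin{proof}
Choose $t\in[\eta,(10g)^{3g^2}\eta]$ such that no $\sigma_{ij}$ lies in $(t,(10g)^3t]$. The edges with $\sigma_{ij}\le t$ form a graph containing $\Gamma_0$, and $\Gamma_0$ is a sum of chordless cycles of this graph. Let $\Gamma$ be one of them, and relabel its vertices as $a_1,b_1,\dots,a_q,b_q$ in cyclic order. Up to sign,
\[
H_\Gamma=\sum_jb_j(a_{j+1}-a_j),
\]
and $|\re H_\Gamma|\le2qt\le\eta'$. The remaining inequality is immediate if $q=2$ or if all the $a_j$ coincide, so we exclude these cases.

Suppose that $|a_2-a_1|$ is the largest of the numbers $|a_{j+1}-a_j|$. Subtract $\re H_\Gamma/(a_2-a_1)$ from $b_1$. This makes $H_\Gamma$ purely imaginary without increasing its modulus, and it changes $\langle h,h'\rangle_\Gamma$ by at most $\eta'$. We can now adjust the $F_i$ and $G_j$ so that $\sigma_{ij}=0$ along $\Gamma$. The other $\sigma_{ij}$ between vertices of $\Gamma$ change by at most $4q^2t$, and so remain positive.

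Put $\ell_j(z):=\re(zb_j)-G_j$ and $\Psi:=\max_{j\le q}\ell_j$. At $a_j$ the maximum is attained by $\ell_{j-1}$ and $\ell_j$ only. Since $q\ge3$, on the open segment $(a_j,a_{j+1})$ it is attained by $\ell_j$ only. The polygon $a_1a_2\cdots a_q$ is therefore simple.

Cut its interior into the cells on which $\Psi=\ell_j$. Let $[z,z']$ be an interior edge of this subdivision, with cell $j$ on its left and cell $j'$ on its right. The integral of $dh$ around the boundary of each cell vanishes, so
\[
\langle h,h'\rangle_\Gamma=\pm\sum_{[z,z']}\big(h'(b_j)-h'(b_{j'})\big)\big(h(z')-h(z)\big).
\]
The same formula holds for $H_\Gamma$, with $h=h'=\mathrm{id}$. The function $\ell_j-\ell_{j'}$ vanishes on $[z,z']$ and is positive to its left. Hence every number $(b_j-b_{j'})(z'-z)$ lies on the negative imaginary axis. Thus
\[
|H_\Gamma|=\sum_{[z,z']}|b_j-b_{j'}|\,|z'-z|\ge|\langle h,h'\rangle_\Gamma| ,
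\]
as required.
\end{proof}

Call a cycle in $G_k(w)$ \emph{$\Delta$-separated} if its left vertices have pairwise distinct suffixes of length $k-\Delta$ and its right vertices have pairwise distinct prefixes of that length.

\begin{proposition}\label{nocycle}
There is $C$ such that the following holds for all large $n$. Suppose that $w\in\cL_n(X)$, $k\le n$, $g\le\log^5n$ and
\[
k>\Delta\ge C\big(K(w)+gK_X(Ck)+g^3+\sqrt k+\log n\big).
\]
Then $G_k(w)$ has no $\Delta$-separated cycle of length at most $2g$.
\end{proposition}

\begin{proof}
Suppose that $l_1,r_1,\dots,l_g,r_g$ is such a cycle $\Gamma_0$. Choose $x^i,y^i\in X\cap[w]$ reading $l_iwr_i$ and $l_{i+1}wr_i$ respectively. Use the coordinates \eqref{coord} with base point $x^1$, and put $a_i:=a(x^i)$ and $b_i:=b(x^i)$. Let $\delta$ be the larger of the diameters of $\{a_i\}$ and $\{b_i\}$, and put
\[
\eta:=|\kappa|\,\delta\,e^{-\chi k+C_2\sqrt k},
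\]
where $C_2$ is a large constant.

\emph{The cycle gives approximate equalities.} Since $k\le n$ we have $|\kappa|\le e^{-\chi k+O(\sqrt k)}$. By \eqref{coord}, on the points just chosen,
\[
\sigma(x,y)=F(x)+G(y)-\re\big(\kappa a(x)b(y)\big)+O(\eta)
\]
for some real functions $F,G$. By Proposition~\ref{sep}, both $a(y^i)-a_{i+1}$ and $b(y^i)-b_i$ have modulus at most $e^{-\chi k+O(\sqrt k)}$. Since $\sigma$ vanishes on the diagonal, it follows that
\[
\sigma(x^{i+1},y^i)+\sigma(y^i,x^{i+1})=O(\eta),\qquad\sigma(y^i,x^i)+\sigma(x^i,y^i)=O(\eta).
\]
All four terms are non-negative, so each is $O(\eta)$. Hence
\[
\sigma(x^{i+1},x^i)=\sigma(x^{i+1},y^i)+\sigma(y^i,x^i)+O(\eta)=O(\eta).
\]
After enlarging $C_2$, Lemma~\ref{planar} applies to the points $a_i$ and $\kappa b_j$.

\emph{Some cycle has $H_\Gamma$ large.} Take Euclidean minimal spanning trees of $\{a_i\}$ and of $\{b_j\}$. For an edge $e$ of the first tree, let $\alpha_e$ be its increment and let $1_e$ be the indicator of its far side. Define $\beta_f$ and $1_f$ similarly for the second tree. By minimality, $|\alpha_e|1_e$ and $|\beta_f|1_f$ are $1$-Lipschitz, and so they extend to $1$-Lipschitz functions on $\C$. For every cycle $\Gamma$ we have
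\[
H_\Gamma=\kappa\sum_{e,f}c_{ef}\,\alpha_e\beta_f,\qquad c_{ef}:=\langle1_e,1_f\rangle_\Gamma\in\mathbb Z,\qquad|c_{ef}|\le2g .
\]
Suppose, by symmetry, that $\delta$ is the diameter of $\{b_j\}$, and let $f$ be a longest edge of the second tree. The weights $1_f(b_{i-1})-1_f(b_i)$ on the points $a_i$ sum to zero and do not all vanish. Hence $c_{ef}\ne0$ on $\Gamma_0$ for some $e$. Therefore $c_{ef}\ne0$ on one of the cycles $\Gamma$ supplied by Lemma~\ref{planar}.

Fix this $\Gamma$, and let $M$ be the largest value of $|\kappa\alpha_e\beta_f|$ over its nonzero coefficients. By $\Delta$-separation and Proposition~\ref{sep},
\begin{equation}\label{Mbig}
M\ge g^{-1}|\kappa|\,\delta\,e^{-\chi(k-\Delta)-O(\sqrt k)}\ge\eta'\exp\big(\chi\Delta-O(g^3+\sqrt k)\big).
\end{equation}
Lemma~\ref{planar} now gives $|H_\Gamma|\ge M/2$ and $|\re H_\Gamma|\le\eta'$.

\emph{Its derivative is large.} By Proposition~\ref{sep}, for each pair $e,f$ there is an integer $j\ge n$ such that
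\[
\log|\kappa\alpha_e\beta_f|=-\chi j+O(\sqrt n),\qquad D\log(\kappa\alpha_e\beta_f)=j\gamma+O(\sqrt n).
\]
Let $j_*$ correspond to a term of modulus $M$. A term of modulus $tM$, with $t\le1$, has $t|j-j_*|=O(\sqrt n)$. Hence $DH_\Gamma=j_*\gamma H_\Gamma+O(g^3\sqrt n\,M)$. By Lemma~\ref{speed} we obtain $|DH_\Gamma|\ge cnM$.

\emph{Conclusion.} Consider the pluriharmonic function
\[
\Phi:=\sum_{(i,j)\in\Gamma}\pm\log|s(T^nx^j)A_wu(x^i)|=\re\sum_{(i,j)\in\Gamma}\pm\log(1+\kappa a_ib_j).
\]
Replace each $x^i$ by a point of $Y$ selected, by a fixed rule, from the word $x^i[-C_3k,n+C_3k)$, where $C_3$ is a large constant. The resulting function $\Phi_\omega$ is $O(g)$ on $U$. It is determined by a list $\omega$ with
\[
K(\omega)=O\big(K(w)+gK_X(C_3k)+g^2\big).
\]
At $A$, the truncation and the linearisation of the logarithms change the value by $O(g\eta)$ and the gradient by $O(gn\eta)$. Thus $|\Phi_\omega(A)|=O(g\eta')$ and $|\nabla\Phi_\omega(A)|\ge cnM\ge e^{-O(n)}$. Corollary~\ref{dioph} gives $M\le n^{O(1)}2^{K(\omega)}\eta'$. This contradicts \eqref{Mbig} if $C$ is large.
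\end{proof}

We also need to limit the length of periodic stretches in $X$.

\begin{lemma}\label{runs}
If a word of $\cL_n(X)$ has period $q$, then $\log n\le C(K_X(q)+\log q+1)$.
\end{lemma}

\begin{proof}
Since $X$ contains no periodic point we may assume that $q$ is large. Let $x\in X$ satisfy $x[-q,(j+1)q)=z^{j+2}$, where $|z|=q$ and $j\ge1$. The periodic point $z^\infty$ belongs to $Y$. Let $\lambda$ be the leading eigenvalue of $S_z$, so that $|\lambda|\le1$. Let $\mu=e_q(z^\infty)$ be the ratio of the other eigenvalue to $\lambda$. Expanding in eigenvectors gives
\[
\varphi(T^{jq}x)S_z^t\psi(x)=c\,\lambda^t(1+\zeta\mu^t)\qquad(t\ge0),
\]
where $\zeta=O(1)$ because $x$ may be spliced with $z^\infty$. If $\zeta=0$, then $u(x)$ or $s(T^{jq}x)$ is an eigenvector of $S_z$. By Proposition~\ref{sep}, $x$ then has a periodic past or future, which is impossible.

The left-hand side has modulus at most one, with equality when $t=j$. Hence $|1+\zeta\mu^t|\le|1+\zeta\mu^j|$ for $t<j$, and so $\re(\zeta\mu^t)=O(|\zeta\mu^j|)$. Since $\mu$ is small, the numbers $c_t:=\cos(\arg\zeta+t\arg\mu)$ are at most $1/10$ for $0\le t<j$. Summing the inequality $(\frac1{10}-c_t)(1+c_t)\ge0$ over these $t$ gives $|\sin\arg\mu|=O(1/j)$.

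By Lemmas~\ref{disc} and \ref{speed} we have $|D\mu|\ge cq|\mu|\ge e^{-O(q)}$. Corollary~\ref{dioph}, applied to the functions $\operatorname{Im}\mu$ indexed by $z$, now gives $j=O(q^32^{K(z)})$.
\end{proof}

\section{Complexity and frequencies}

This section is devoted to the following result.

\begin{proposition}\label{linear}
We have $p(n)=O(n)$. For every invariant measure $\nu$ on $X$, the additive group generated by the numbers $\nu[v]$ is finitely generated.
\end{proposition}

\begin{proof}[Proof for $\F=\R$]
Fix a large $n_0$ and a word $w\in\cL_{n_0}(X)$. By \eqref{cross} and \eqref{slack},
\[
\kappa\,(a(x)-a(y))(b(x)-b(y))\ge0\qquad(x,y\in X\cap[w]).
\]
Hence, of any two subsets of $X\cap[w]$ of the forms $\{a<t\}$ and $\{\kappa b<t'\}$, one contains the other.

By Proposition~\ref{sep} there is $j_0$ with the following property for every $k$. If two points have pasts which differ within the last $k$ symbols, then the distance between their $a$-values exceeds the $a$-diameter of the past cylinder of depth $k+j_0$ containing either point. Thus two past cylinders of depth $k+j_0$ which lie in different cylinders of depth $k$ have $a$-images with disjoint convex hulls. It follows that the indicator of a past cylinder of depth $k$ is an integer combination of indicators of sets $\{a<t\}$, each of which is a union of past cylinders of depth $k+j_0$. The same applies to $\kappa b$ and the symbols following $w$.

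Multiply two such expressions and use the nesting property. We find that the indicator of $lwr$, with $|l|=|r|=k$, is an integer combination of indicators of words $l'w$ and $wr'$ with $|l'|=|r'|=k+j_0$. In particular $p(n_0+2k)\le2p(n_0+k+j_0)$, which gives $p(n)=O(n)$. By induction, all the frequencies are generated by those of words of length $n_0+2j_0+1$.
\end{proof}

For the complex case we require two combinatorial lemmas. The first is a standard bound of Moore type, which we prove by growing balls as in \cite{Awe}.

\begin{lemma}\label{moore}
A graph with $V$ vertices, $c$ components and no cycle of length at most $2g$ has at most $V^{1+1/g}-c$ edges.
\end{lemma}

\begin{proof}
Consider the balls $B_r$ about some vertex. There is $r<g$ with $|B_{r+1}|\le V^{1/g}|B_r|$. The edges meeting $B_r$ form a tree on $B_{r+1}$, so there are at most $V^{1/g}|B_r|-1$ of them. Delete $B_r$ and repeat. At least one ball is used in each component.
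\end{proof}

The \emph{Rauzy graph} of order $n$ has vertex set $\cL_n(X)$ and edge set $\cL_{n+1}(X)$.

\begin{lemma}\label{tiles}
If $p(n)=O(n)$, then for each $n$ there are $O(1)$ words of $\cL(X)$, each of length $O(n)$, which together contain every word of $\cL_n(X)$.
\end{lemma}

\begin{proof}
Choose $n'\in[n,2n]$ with $p(n'+1)-p(n')=O(1)$. The Rauzy graph of order $n'$ is strongly connected, is not a single cycle, and has $O(1)$ branching vertices. Take the words spelled by its maximal non-branching paths.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{linear} for $\F=\C$]
Let $n/4\le k\le n$ and $\Delta_0<k$, and suppose that $g$ and $\Delta:=\lfloor\Delta_0/2g\rfloor$ satisfy the hypotheses of Proposition~\ref{nocycle} for every $w\in\cL_n(X)$ and every depth at most $n$. We claim that
\begin{equation}\label{rec}
p(n+2k-2\Delta_0)\le\big(2p(n+k)\big)^{1+1/g}-p(n).
\end{equation}
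For each word of length $n+2k-2\Delta_0$, choose one extension by $\Delta_0$ symbols on each side. These extensions are the edges of a subgraph of the disjoint union of the graphs $G_k(w)$. The subgraph has at most $2p(n+k)$ vertices and at least $p(n)$ components.

Suppose that it has a cycle of length at most $2g$. The lengths of the longest common suffixes of its left vertices, and of the longest common prefixes of its right vertices, take fewer than $2g$ values. Some interval $[k'-\Delta,k')\subset[k-\Delta_0,k)$ therefore avoids them all. Truncate the vertices to length $k'$. The edges remain distinct, so we obtain a closed trail in $G_{k'}(w)$, and this contains a $\Delta$-separated cycle. That contradicts Proposition~\ref{nocycle}, and \eqref{rec} follows from Lemma~\ref{moore}.

\emph{Linear complexity.} Since $K_X(n)=o(n)$, we may first take $k=n$, $\Delta_0=\lfloor n/4\rfloor$ and any fixed $g$. Iterating \eqref{rec} gives $\log p(n)=O(n^\varepsilon)$ for every $\varepsilon>0$. Then \eqref{dict}, with $L=\lceil\log^{40}n\rceil$, gives $K_X(n)=O(n/\log^{20}n)$.

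We may therefore take $g=\lceil\log^4n\rceil$ and $\Delta_0=\lfloor n/\log^2n\rfloor$. Iterating \eqref{rec} with $k=n$ now gives $\log p(n)=O(\log n)$. Hence \eqref{rec} becomes
\[
p(n+2k-2\Delta_0)-p(n+k)\le p(n+k)-p(n)+O\big(p(n+k)/\log^3n\big).
\]
Start from a pair $(n,k)$ with $n/4\le k\le n/2$. Apply this inequality to $(n,k)$, and then to $(n,2k-2\Delta_0)$. We obtain a new pair $n':=n+2k-2\Delta_0$, $k':=2k-4\Delta_0$, which again satisfies $n'/4\le k'\le n'/2$. In this step the quantity
\[
\max\big\{p(n),\,2(p(n+k)-p(n))\big\}
\]
is multiplied by at most $2+O(\log^{-3}n)$, while $k$ is multiplied by $2-O(\log^{-2}n)$. These errors are summable along the iteration, so $p(n)=O(n)$. By \eqref{dict} with $L=\lceil n^{1/3}\rceil$ we also have $K_X(n)=O(n^{3/4})$.

\emph{Frequencies.} It suffices to show that if $v\in\cL(X)$ is long enough, then $\nu[v]$ is an integer combination of frequencies of shorter words. Let $v^{(t)}$ denote $v$ with $t$ symbols removed from each end. Let $t$ be the largest power of two, not exceeding $|v|/100$, for which $v^{(t)}$ has least period greater than $10t$. Since $X$ has no periodic point, $t$ exists and tends to infinity with $|v|$. Put $w:=v^{(t)}$ and $n:=|w|$.

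We claim that $K(w)+\log n=O(t^{3/4})$. This is clear if $t>|v|/200$. Otherwise $v^{(2t)}$ has a period at most $20t$, so $\log n=O(t^{3/4})$ by Lemma~\ref{runs}. The word $w$ is then determined by its length, its first and last $t$ symbols, and one period of $v^{(2t)}$. This proves the claim.

Next, $G_{2t}(w)$ has $O(1)$ vertices. By Lemma~\ref{tiles} we need only consider the occurrences of $w$ in $O(1)$ words of length $O(n)$. By the theorem of Fine and Wilf, two occurrences at distance at most $n/2$ are separated by a multiple of the least period of $w$, which exceeds $2t$. Hence, among the occurrences starting in any $n/2$ consecutive positions, all but the first are preceded by the same $2t$ symbols. Likewise all but the last are followed by the same $2t$ symbols.

We may therefore choose $k\in[t,2t)$ and $\Delta\ge ct$ such that every cycle in $G_k(w)$ is $\Delta$-separated. By Proposition~\ref{nocycle}, $G_k(w)$ is a forest. Give each edge the weight $\nu[lwr]$. The total weights at the vertices are $\nu[lw]$ and $\nu[wr]$, which are frequencies of words of length $n+k<|v|$. Removing leaves one at a time expresses every edge weight as an integer combination of these. Since $k\ge t$, the number $\nu[v]$ is a sum of edge weights, and the proof is complete.
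\end{proof}

\section{Analytic continuation: proof of Theorem~\ref{main}}

We return to the general case $\F\in\{\R,\C\}$. Let $\mathcal D\subset GL_2(\C)^m$ be the open set of tuples at which $X$ is dominated, and let $\mathcal V$ be its component containing $U$. Note that $\mathcal V$ is invariant under multiplication of the individual matrices by nonzero scalars.

Let $\mathcal C_n$ be the set of periodic sequences spelled by simple cycles of the Rauzy graph of order $n$. Each $z\in\mathcal C_n$ has a period $q=O(n)$. We let $\lambda_z$ denote the function $A'\mapsto q^{-1}\log\rho(A'(z,q))$. For large $n$ these functions are pluriharmonic and uniformly bounded near any given compact subset of $\mathcal V$.

\begin{lemma}\label{ties}
At every point of $\mathcal V$, all invariant measures on $X$ have the same top Lyapunov exponent $\lambda$. Moreover $\max_{z\in\mathcal C_n}|\lambda_z-\lambda|=O(n^{-3})$, locally uniformly on $\mathcal V$.
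\end{lemma}

\begin{proof}
At $A$, the function
\[
\log|d_1(x)|+\log\|u(Tx)\|-\log\|u(x)\|-\log\varrho(A)
\]
is H\"older on $Y$, and it vanishes on $X$ by Lemma~\ref{calib}. Hence $\lambda_z(A)-\lambda_{z'}(A)=O(\tau^{n/2})$ for $z,z'\in\mathcal C_n$.

The period blocks of $z$ and $z'$ are concatenations of $O(1)$ words of $\cL(X)$ of length at most $n$. So the pair has Kolmogorov complexity less than $n^{4/5}$ when $n$ is large. Fix an integer $L$. There are at most $2^{n^{4/5}}$ pairs of periodic points of $Y$ with this complexity. If such a pair has $\sup_Q|\lambda_z-\lambda_{z'}|\ge n^{-L}$, then by Lemma~\ref{small}(2) the difference is smaller than $\tau^{n/3}$ only on a set of measure $O(\exp(-cn/(L\log n)))$. By the Borel--Cantelli lemma, and since $A$ is typical, for every $L$ we have
\[
\max_{z,z'\in\mathcal C_n}\sup_Q|\lambda_z-\lambda_{z'}|\le n^{-L}\quad\text{for all large }n .
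\]

If $\F=\R$, each difference is the real part of a bounded holomorphic function which is real on $Q$. The two-constants theorem then extends the estimate to a complex ball. In either case, the three-balls inequality along a chain of balls shows that the differences are $O(n^{-3})$ on any compact subset of $\mathcal V$.

Finally, the weights which an invariant measure on $X$ gives to $\cL_{n+1}(X)$ are a convex combination of those given by the orbits in $\mathcal C_n$. Its exponent is therefore exponentially close to a convex combination of the $\lambda_z$. Both assertions follow.
\end{proof}

The next lemma is related to the uniformity theorems of Damanik and Lenz \cite{DL}. We do not know that $X$ satisfies their hypothesis, so we argue with harmonic measure instead.

\begin{lemma}\label{boundary}
Let $\zeta\mapsto B(\zeta)$ be a polynomial map from $\C$ to $SL_2(\C)^m$, and let $\Omega\subset\C$ be a bounded domain with $B(\Omega)\subset\mathcal V$. Put
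\[
\Lambda(\zeta):=\lim_{n\to\infty}\frac1n\max_{v\in\cL_n(X)}\log|B_v(\zeta)| ,
\]
and let $\omega$ be the harmonic measure of $\Omega$ at a point $\zeta_0$. Then $\int\Lambda\,d\omega=\Lambda(\zeta_0)$. Moreover, for $\omega$-almost every $\zeta$, either $\Lambda(\zeta)=0$ or $B(\zeta)\in\mathcal D$.
\end{lemma}

\begin{proof}
Along powers of two the limit is decreasing, so $\Lambda$ is subharmonic, non-negative and locally bounded. On $\Omega$ it equals $\lambda\circ B$ and is harmonic. Its Riesz measure is thus carried by the complement of $\Omega$. Since $\Lambda$ is locally bounded, this measure does not charge the polar set of irregular boundary points. For every other point $\xi\notin\Omega$ we have $\int\log|\zeta-\xi|\,d\omega(\zeta)=\log|\zeta_0-\xi|$; see \cite[Chapter 4]{Ran}. This proves the first assertion.

Take any sequence of words $v\in\cL(X)$ with $|v|\to\infty$. The subharmonic functions $|v|^{-1}\log|B_v|$ are uniformly bounded on $\overline\Omega$, and their upper limit is at most $\Lambda$. At $\zeta_0$ they converge to $\Lambda(\zeta_0)$, because all invariant measures have the same exponent there. By the sub-mean inequality and the first assertion, they converge to $\Lambda$ in $L^1(\omega)$.

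Fix $\varepsilon>0$. By Lemma~\ref{tiles} there is a set of $O_\varepsilon(1)$ words of $\cL(X)$ such that each word of length $n$ or $2n$ is obtained from one of them by adding at most $\varepsilon n$ symbols at each end. Adding these symbols changes $\log|B_v|$ by $O(\varepsilon n)$. Hence
\[
\max\Big\{\big|\,|v|^{-1}\log|B_v|-\Lambda\big|:v\in\cL_n(X)\cup\cL_{2n}(X)\Big\}
\]
tends to zero in $\omega$-measure, and so almost everywhere along a subsequence. At a point of convergence where $\Lambda>0$, Lemma~\ref{aval} applies for large $n$ in the subsequence, with $N=n$ and $\delta=e^{-n\Lambda/2}$.
\end{proof}

Consider the Schr\"odinger operators $(\mathsf H_x\xi)_n=\xi_{n+1}+\xi_{n-1}+x_n\xi_n$ on $\ell^2(\mathbb Z)$, for $x\in X$. Their transfer matrices form the tuple
\[
W(E):=\big(W_1(E),\dots,W_m(E)\big),\qquad W_i(E):=\begin{pmatrix}E-i&-1\\1&0\end{pmatrix}.
\]
Fix an ergodic measure $\nu$ on $X$. We use the following classical facts, for which see also \cite{DF,DF2}.
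\begin{enumerate}
\item[(a)] The spectrum $\Sigma\subset\R$ does not depend on $x$, and for $E\in\C$ we have $W(E)\in\mathcal D$ if and only if $E\notin\Sigma$ \cite{Joh}.
\item[(b)] The density of states measure $d\mathsf N$ is non-atomic and has support $\Sigma$. The Lyapunov exponent of $\nu$ at $W(E)$ is $\int\log|E-t|\,d\mathsf N(t)$.
\item[(c)] For $t\in\R\setminus\Sigma$, the number $\mathsf N(t):=\int_{-\infty}^td\mathsf N$ belongs to the group generated by the numbers $\nu[v]$ \cite{BBG}.
\item[(d)] Since the potential takes finitely many values and is aperiodic, its Lyapunov exponent is positive for Lebesgue almost every real $E$ \cite{Kot}.
\end{enumerate}

\begin{lemma}\label{reach}
We have $W(E)\in\mathcal V$ for all $E\in\C\setminus\Sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set of tuples of rank one matrices all of whose pairwise products, including squares, are nonzero. This set is a continuous image of the complement of a hypersurface in $\C^{4m}$, so it is connected. By Lemma~\ref{aval} with $N=1$, it has a connected open neighbourhood whose invertible members lie in $\mathcal D$. These invertible members form a connected set $\mathcal U$.

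Rescale $A$ to a tuple $\hat A\in\mathcal V\cap SL_2(\C)^m$. No $\hat A_i$ is scalar, so there is a nonzero nilpotent matrix $J$ whose kernel is not an eigenline of any $\hat A_i$. Put $B_i(\zeta):=\hat A_i(I+\zeta J)$, and let $\Omega$ be the component of $B^{-1}(\mathcal D)$ containing $0$. If $\Omega$ were bounded, then Lemma~\ref{boundary} would give $\Lambda=0$ almost everywhere on $\partial\Omega$. We would then have $\Lambda(0)=0$, which contradicts domination.

Thus $\Omega$ is unbounded. Since $B(\zeta)/\zeta\to(\hat A_iJ)_i\in\mathcal R$ as $\zeta\to\infty$, the set $\mathcal U$ meets $\mathcal V$ and is therefore contained in it. Also $W(E)/E$ converges to a point of $\mathcal R$ as $E\to\infty$. The lemma follows from (a), because $\C\setminus\Sigma$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $t\in\R\setminus\Sigma$ lie in a bounded gap. Take a circle which crosses the real axis at $t$ and at a point to the left of $\Sigma$. By (b), the flux of $\lambda\circ W$ through this circle is $2\pi\mathsf N(t)$.

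Let $z\in\mathcal C_n$ have period $q=O(n)$. For large $n$, the leading eigenvalue of the transfer matrix over one period of $z$ is a single-valued nonvanishing holomorphic function near the circle. The flux of $\lambda_z\circ W$ is therefore $2\pi r_n$, where $r_n\in q^{-1}\mathbb Z$. By Lemmas~\ref{ties} and \ref{reach} we have $|r_n-\mathsf N(t)|=O(n^{-3})$. The denominators are $O(n)$, so $r_n=r_{n+1}$ for all large $n$. Hence $\mathsf N(t)$ is rational.

The rational elements of a finitely generated subgroup of $\R$ have bounded denominators. By (c) and Proposition~\ref{linear}, the function $\mathsf N$ therefore takes only finitely many values on $\R\setminus\Sigma$. By (b), distinct gaps give distinct values and $\Sigma$ has no isolated points. Thus $\Sigma$ contains an interval $I$.

Apply Lemma~\ref{boundary} to $W$ and the upper half-disc with diameter $I$. Harmonic measure is equivalent to Lebesgue measure on $I$, and no point of $W(I)$ belongs to $\mathcal D$. The Lyapunov exponent therefore vanishes almost everywhere on $I$, contradicting (d).

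We conclude that for typical $A\in Q$, and for every extremal norm, $Z$ has no infinite minimal subshift. Countably many sets $Q$ cover $\mathcal O$, and the theorem is proved.
\end{proof}

\end{document}
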